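\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}_m}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[All spectral gaps]{\bf Estimates on all spectral gaps by the fundamental gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the eigenvalues of a compact weighted manifold with nonnegative Bakry-\'Emery Ricci curvature and convex or empty boundary satisfy $\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le 200\sqrt{\mu_1}$, for every $k$ and in every dimension. This follows from a version of Buser's inequality for all consecutive gaps, valid under any lower curvature bound. As applications, the fundamental gap of a Schr\"odinger operator with convex potential controls all its higher gaps, and $\mu_{k+1}/\mu_k$ is bounded by a universal constant, which answers a question going back to Funano and Shioya.
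\end{abstract}

\section{Introduction}
Let $\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $\mathcal L_q=\Delta-q$ on a bounded convex domain in $\mathbb R^n$ of diameter $D$, with $q$ convex. Brascamp and Lieb \cite{BL} showed that the ground state $\phi_0$ is log-concave. Andrews and Clutterbuck \cite{AC} made this quantitative and deduced $\lambda_1-\lambda_0\ge 3\pi^2/D^2$. Ni \cite{Ni} extended their estimate to the heat kernel and gave an elliptic proof of the gap theorem.

In these works $\lambda_1-\lambda_0$ is viewed as the first nonzero eigenvalue of an operator $L=\Delta-\langle\nabla V,\nabla\,\cdot\,\rangle$ with $\Ric+\nabla^2V\ge0$, namely the one with $V=-2\log\phi_0$. Let $0=\mu_0<\mu_1\le\mu_2\le\cdots$ be the eigenvalues of such an operator. The first gap is well understood. By Cheeger \cite{Ch}, Buser \cite{Bu} and Ledoux \cite{Le}, $\sqrt{\mu_1}$ is comparable, with universal constants, to the Cheeger constant $h$.

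Much less is known about the other gaps. Funano and Shioya \cite{FS} proved $\mu_k\le C_k\mu_1$, and Liu \cite{Liu} obtained the optimal order $\mu_k\le Ck^2\mu_1$. Such bounds do not exclude one large jump between neighbouring eigenvalues. This led to the question whether $\mu_{k+1}\le C\mu_k$ with a universal $C$ (cf. \cite{FS, Fu1}, and \cite{Fu2} for a bound on convex domains which depends on $n$ and $k$). On a fixed closed manifold the sharp Weyl law \cite{Ho} gives $\mu_{k+1}-\mu_k=O(\sqrt{\mu_k})$, but with a constant which that argument does not control by the Ricci curvature. The explicit gap estimates of Payne-P\'olya-Weinberger type \cite{PPW, Li, CZY} rely on special structure, such as Euclidean coordinates or homogeneity.

Here we show that the first gap controls every other gap, with the optimal order and independently of the dimension. {\it Precisely, if $M$ is compact and connected, with convex or empty boundary, and $\Ric+\nabla^2V\ge0$, then for all $k\ge0$
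\begin{equation}\label{main0}
\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le 100\,h\le 200\sqrt{\mu_1}.
\end{equation}
If only $\Ric+\nabla^2V\ge-K$, then $\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le C(h+\sqrt K)$ with $C$ universal.} The case $k=0$ of (\ref{main0}) is the Buser-Ledoux inequality, and summing over $k$ recovers Liu's theorem, in both cases with a larger constant. We are not aware of an earlier estimate of this order for general $k$, even for $V=0$ and with a constant depending on $n$. On an interval $\sqrt{\mu_{k+1}}-\sqrt{\mu_k}=\sqrt{\mu_1}$ for all $k$, so only the numerical constant can be improved.

The proof constructs, for every large $\omega$, an approximate eigenfunction $Ae^{i\omega\theta}$ with eigenvalue $\omega^2$. On noncompact manifolds it is classical to take for $\theta$ a smoothed distance function (cf. \cite{CL}). Such a choice meets two difficulties here: the Laplacian comparison is not dimension-free, and the cut locus produces errors which are too large in $L^2$. We instead obtain $A$ and $\theta$ together from a nonlinear elliptic system, and bound the errors by the Bochner formula.

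The system is a regularization of the equations for the transport density in Monge's problem. Estimating that density by differentiating the equation goes back to De Pascale, Evans and Pratelli \cite{DEP}, and Evans \cite{Ev} built approximate eigenfunctions from a coupled eikonal and transport system. Our contribution is a regularization for which all the errors are controlled by the lower curvature bound alone.

As an application we obtain, for convex potentials on convex domains,
\begin{equation}\label{main1}
\sqrt{\lambda_{k+1}-\lambda_0}-\sqrt{\lambda_k-\lambda_0}\le200\sqrt{\lambda_1-\lambda_0}.
\end{equation}
The universal bound on $\mu_{k+1}/\mu_k$, and gap estimates in terms of the diameter, are derived in the last section.

\section{A nonlinear system for the amplitude and the phase}
Let $M$ be a compact connected Riemannian manifold. Its boundary, if not empty, is smooth and convex, meaning that the second fundamental form $\operatorname{II}$ with respect to the exterior normal $\nu$ is nonnegative. Let $V\in C^\infty(M)$ be normalized so that $dm=e^{-V}d\mathrm{vol}$ is a probability measure, and assume that
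\begin{equation}\label{curv}
\Ric+\nabla^2V\ge-K,\qquad K\ge0.
\end{equation}
Put $\dv \xi=\operatorname{div}\xi-\langle\nabla V,\xi\rangle$ and $L=\dv\nabla$. The Neumann eigenvalues of $-L$, repeated with multiplicity, are $0=\mu_0<\mu_1\le\cdots$. In Sections 2--4 all integrals and norms are taken with respect to $m$, and $\|\cdot\|$ is the $L^2$-norm.

Fix $u\in C^\infty(M)$ with $0\le u\le1$, and positive numbers $\omega,c,\ell,\epsilon$. We study the system
\begin{eqnarray}
\dv(\rho\nabla\theta)&=&-\sigma,\qquad \sigma\doteqdot c\left(u-\frac{\theta}{\ell}\right),\label{eq1}\\
L(\rho^2)&=&\omega^2\rho\left(1-|\nabla\theta|^2\right)-\epsilon,\label{eq2}
\end{eqnarray}
with $\partial_\nu\rho=\partial_\nu\theta=0$ on $\partial M$. The first equation is a transport equation and the second a regularized eikonal equation. The term $\theta/\ell$ limits the range of $\theta$, and $\epsilon$ keeps $\rho$ positive.

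\begin{theorem}\label{exist}
The system has a solution $\rho,\theta\in C^\infty(M)$ with $0\le\theta\le\ell$ and
$$
\rho_*\doteqdot\frac{\epsilon}{\omega^2}\le\rho\le\rho^*\doteqdot\frac{\epsilon}{\omega^2}+c\ell+\frac{\omega^2\ell^2}{4}.
$$
\end{theorem}

\begin{proof}
We remove the quadratic term by the substitution $\Psi=2\rho+\frac12\omega^2\theta^2$, a device familiar from the thermistor problem \cite{Ci}. Let $\mathcal K=\{\rho\in C(M)\,|\,\rho_*\le\rho\le\rho^*\}$. For $\rho\in\mathcal K$ let $\theta$, and then $\Psi$, be the weak solutions of the linear Neumann problems
\begin{equation}\label{lin}
-\dv(\rho\nabla\theta)+\frac c\ell\,\theta=cu,\qquad
-\dv(\rho\nabla\Psi)+\frac{\omega^2}{2}\Psi=\epsilon+\omega^2\theta\sigma+\frac{\omega^4}{4}\theta^2,
\end{equation}
where $\sigma=c(u-\theta/\ell)$. The weak maximum principle gives $0\le\theta\le\ell$, hence $|\sigma|\le c$, and then $|\Psi|\le2\rho^*$. Define $T\rho=\frac12\Psi-\frac14\omega^2\theta^2$, so that $T\rho\le\rho^*$.

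Since $\dv(\rho\,\theta\nabla\theta)=\rho|\nabla\theta|^2-\theta\sigma$, we have
\begin{equation}\label{T}
-2\dv(\rho\nabla T\rho)+\omega^2T\rho=\epsilon+\omega^2\rho|\nabla\theta|^2
\end{equation}
when tested against bounded $H^1$-functions. Testing against $(\rho_*-T\rho)_+$ shows that $T\rho\ge\rho_*$. Thus $T$ maps $\mathcal K$ into itself.

By the De Giorgi-Nash estimate up to the boundary (cf. \cite{Lb}), $\theta$ and $\Psi$ are bounded in some $C^\alpha(M)$, and also in $H^1$, uniformly for $\rho\in\mathcal K$. Hence $T\mathcal K$ is precompact. Together with the uniqueness for (\ref{lin}), these bounds also show that $T$ is continuous. Schauder's theorem gives a fixed point $\rho\in C^\alpha(M)$, and for it (\ref{T}) is (\ref{eq2}).

Finally, if $\rho\in C^{j,\alpha}$, the Schauder theory for (\ref{lin}) gives $\theta,\Psi\in C^{j+1,\alpha}$, and so $\rho\in C^{j+1,\alpha}$. Therefore the solution is smooth, and it satisfies the boundary conditions classically.
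\end{proof}

\section{Integral estimates}
In this section the curvature enters only through the following form of the Bochner formula.

\begin{lemma}\label{bochner}
If $F$ and $\eta\ge0$ are smooth and satisfy the Neumann condition, then
\begin{equation}\label{B}
\frac12\int|\nabla F|^2L\eta+\int LF\,\dv(\eta\nabla F)\ge-K\int\eta|\nabla F|^2.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{curv}), $\frac12L|\nabla F|^2-\langle\nabla F,\nabla LF\rangle\ge-K|\nabla F|^2$. On the boundary, $\partial_\nu|\nabla F|^2=-2\operatorname{II}(\nabla F,\nabla F)\le0$. Multiply the first inequality by $\eta$ and integrate by parts.
\end{proof}

For the rest of this section assume that
\begin{equation}\label{Kl}
K\ell^2\le\tfrac14.
\end{equation}
For each $\epsilon\in(0,1]$ choose a solution as in Theorem \ref{exist}. We write $o(1)$ for a quantity which tends to $0$ with $\epsilon$, all other data being fixed. Let $N=\langle\nabla\rho,\nabla\theta\rangle$ and
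$$
S=\|\sigma\|,\qquad X=\left\|\rho^{-1/2}L(\rho^2)\right\|,\qquad Y=\|N\|,\qquad Z=\|\rho\nabla\theta\|.
$$
Since $\int\rho|\nabla\theta|^2=\int\sigma\theta\le c\ell$, the quantities $\sup\rho$, $S$ and $Z$ stay bounded as $\epsilon\to0$.

\begin{lemma}\label{apriori}
We have
$$
X\le\tfrac32\,\omega S+o(1),\qquad Y\le\tfrac87S+o(1),\qquad K\int\rho|\nabla\rho|^2\le\tfrac17\,\omega^2S^2+o(1).
$$
\end{lemma}

\begin{proof}
Apply (\ref{B}) with $F=\theta$ and $\eta=\rho^2$. By (\ref{eq1}),
\begin{equation}\label{N}
\rho L\theta=-\sigma-N,\qquad \dv(\rho^2\nabla\theta)=\rho(N-\sigma).
\end{equation}
So the second integral in (\ref{B}) equals $S^2-Y^2$. By (\ref{eq2}),
\begin{equation}\label{eik}
|\nabla\theta|^2=1-\frac{L(\rho^2)+\epsilon}{\omega^2\rho}.
\end{equation}
Since $\int L(\rho^2)=0$ and $\int\rho^{-1}L(\rho^2)=2\int\rho^{-1}|\nabla\rho|^2\ge0$, the first term in (\ref{B}) is at most $-X^2/(2\omega^2)$. Hence
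\begin{equation}\label{key}
\frac{X^2}{2\omega^2}+Y^2\le S^2+KZ^2.
\end{equation}
In particular $X$ and $Y$ stay bounded as $\epsilon\to0$.

It remains to absorb $KZ^2$. Multiplying (\ref{eq2}) by $\rho$ and integrating gives
\begin{equation}\label{rho2}
\omega^2\|\rho\|^2+2\int\rho|\nabla\rho|^2=\omega^2Z^2+o(1).
\end{equation}
By (\ref{N}), (\ref{rho2}) and $0\le\theta\le\ell$,
$$
Z^2=-\int\left(\theta-\frac\ell2\right)\rho(N-\sigma)\le\frac\ell2\|\rho\|(S+Y)\le\frac\ell2Z(S+Y)+o(1).
$$
Thus $Z\le\frac\ell2(S+Y)+o(1)$, and (\ref{Kl}) gives $KZ^2\le\frac18(S^2+Y^2)+o(1)$. Now (\ref{key}) becomes
$$
\frac{X^2}{2\omega^2}+\frac78Y^2\le\frac98S^2+o(1),
$$
which contains the first two claims. It also gives $KZ^2\le\frac27S^2+o(1)$, and the third claim follows from (\ref{rho2}).
\end{proof}

We now define the approximate eigenfunction by
$$
\psi=Ae^{i\omega\theta},\qquad A=(1+\rho^2)^{1/4}-1.
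$$
It satisfies the Neumann condition. As a function of $\rho$, $A$ has derivative $A'=\frac12\rho(1+\rho^2)^{-3/4}$, which is largest at $\rho^2=2$. From this and $\rho\le(1+A)^2$ one checks that
\begin{equation}\label{A}
0\le A'\le\tfrac13,\qquad 0\le A\le\min\left\{\tfrac13\rho,\sqrt\rho\right\},\qquad \rho\le2+2A^2.
\end{equation}

\begin{lemma}\label{quasi}
$\|(L+\omega^2)\psi\|\le\frac72\,\omega S+o(1)$.
\end{lemma}

\begin{proof}
Direct calculation, using (\ref{N}) and (\ref{eik}), shows that
\begin{equation}\label{error}
e^{-i\omega\theta}(L+\omega^2)\psi=LA+\frac A\rho\left(L(\rho^2)+\epsilon\right)+i\omega\left[\left(2A'-\frac A\rho\right)N-\frac A\rho\,\sigma\right].
\end{equation}
By (\ref{A}) and Lemma \ref{apriori}, the second term has norm at most $X+\epsilon\le\frac32\omega S+o(1)$. The imaginary part has norm at most $\omega(\frac23Y+\frac13S)\le\frac{23}{21}\omega S+o(1)$.

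To estimate $LA$, let
$$
Q=1+\rho^2,\qquad W=\frac{LQ}{Q},\qquad y=|\nabla\log Q|^2,\qquad \|f\|_*^2=\int Q^{3/2}f^2.
$$
Then $L\log Q=W-y$ and $L(Q^s)=sQ^s\big(W+(s-1)y\big)$. Since $Q^{1/2}\ge\rho$, we have $\|W\|_*\le X$. Apply (\ref{B}) with $F=\log Q$ and $\eta=Q^{3/2}$, noting that $\dv(\eta\nabla F)=\frac23L\eta$. The result is
$$
\int Q^{3/2}\left(W+\frac y2\right)\left(W-\frac y4\right)\ge-K\int Q^{3/2}y\ge-4K\int\rho|\nabla\rho|^2.
$$
The term $y^2$ appears on the left with a negative sign. Hence Lemma \ref{apriori} gives
$$
\|y\|_*^2\le8X^2+2X\|y\|_*+32K\int\rho|\nabla\rho|^2\le\left(18+\tfrac{32}{7}\right)\omega^2S^2+\big(3\omega S+o(1)\big)\|y\|_*+o(1),
$$
and so $\|y\|_*\le7\omega S+o(1)$. As $LA=\frac14Q^{1/4}(W-\frac34y)$ and $Q\ge1$,
$$
\|LA\|\le\tfrac14\left(\|W\|_*+\tfrac34\|y\|_*\right)\le\tfrac{27}{16}\,\omega S+o(1).
$$
The real part of (\ref{error}) therefore has norm at most $\frac{51}{16}\omega S+o(1)$. The lemma follows since $(\frac{51}{16})^2+(\frac{23}{21})^2<(\frac72)^2$.
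\end{proof}

Next we compare $S$ with $\|\psi\|$. Let $a$ and $p$ be positive numbers such that
\begin{equation}\label{ap}
\sup|\nabla u|\le a,\qquad\int|\nabla u|\le p,
\end{equation}
and put $I=\int\rho|\nabla u|$.

\begin{lemma}\label{mass}
If $\omega^2\ge2ca$, then
$$
S^2\le2cI+o(1),\qquad\int\rho|\nabla\theta|^2\le\tfrac32\,\ell I+o(1).
$$
\end{lemma}

\begin{proof}
By (\ref{eik}),
$$
\rho|\nabla\theta|\le\frac\rho2\left(1+|\nabla\theta|^2\right)\le\rho+\frac{|L(\rho^2)|}{2\omega^2}.
$$
Multiply (\ref{eq1}) by $\sigma$ and integrate. Then
\begin{eqnarray*}
S^2+\frac c\ell\int\rho|\nabla\theta|^2&=&c\int\rho\langle\nabla\theta,\nabla u\rangle\ \le\ cI+\frac{c}{2\omega^2}X\sqrt{aI}\\
&\le&cI+\frac14S^2+\frac{9c^2a}{16\,\omega^2}I+o(1)\ \le\ \frac14S^2+\frac32cI+o(1).
\end{eqnarray*}
In the second line we used Lemma \ref{apriori} and $\omega^2\ge2ca$.
\end{proof}

\begin{corollary}\label{criterion}
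Let $u,a,p,c,\ell$ satisfy (\ref{Kl}) and (\ref{ap}). Assume that for each $\omega$ with $\omega^2\ge2ca$ we have $I\ge4p$ for all sufficiently small $\epsilon$. Then for all $k\ge0$
$$
\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le10\sqrt{2ca}.
$$
\end{corollary}

\begin{proof}
Let $\omega^2=\frac12(\mu_k+\mu_{k+1})$. If $\omega^2<2ca$, then $\mu_{k+1}<4ca$ and we are done.

Otherwise, (\ref{A}) gives $I\le2p+2a\|A\|^2$. Since $I\ge4p$, it follows that $4p\le I\le4a\|A\|^2$. So $\|\psi\|^2\ge p/a$ uniformly in $\epsilon$, and Lemma \ref{mass} gives $S^2\le8ca\|\psi\|^2+o(1)$.

The distance from $\omega^2$ to the spectrum of $-L$ is $\frac12(\mu_{k+1}-\mu_k)$. By the spectral theorem and Lemma \ref{quasi},
$$
\frac{\mu_{k+1}-\mu_k}{2}\le\frac{\|(L+\omega^2)\psi\|}{\|\psi\|}\le\frac72\sqrt{8ca}\;\omega+o(1).
$$
Let $\epsilon\to0$, and use $\frac72\sqrt8<10$ and $\sqrt2\,\omega\le\sqrt{\mu_k}+\sqrt{\mu_{k+1}}$.
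\end{proof}

\section{Buser's inequality for consecutive eigenvalues}
Recall that the perimeter $\Per(E)$ of a Borel set $E$ is the infimum of $\liminf\int|\nabla f_j|$ over Lipschitz functions $0\le f_j\le1$ converging to $1_E$ in $L^1$. The Cheeger constant is
$$
h=\inf\left\{\frac{\Per(E)}{m(E)}\,\Big|\,0<m(E)\le\frac12\right\}.
$$
It is positive, and Cheeger's inequality \cite{Ch} asserts that $h\le2\sqrt{\mu_1}$.

\begin{theorem}\label{main}
Let $M$, $V$ and $K$ be as in Section 2. Then for every $k\ge0$
\begin{equation}\label{mainK}
\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le2\cdot10^5\left(h+\sqrt K\right).
\end{equation}
If $K=0$, then (\ref{main0}) holds.
\end{theorem}

For the proof we apply Corollary \ref{criterion} to a smoothing of an almost isoperimetric set. Let $P_t=e^{tL}$ be the Neumann heat semigroup. The following estimates are those of Ledoux's proof of Buser's inequality \cite{Le}.

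\begin{lemma}\label{heat}
If $E$ has finite perimeter and $t>0$, then $u=P_t1_E$ is smooth, $0\le u\le1$, and
$$
\sup|\nabla u|\le\frac{e^{Kt}}{\sqrt{8t}},\qquad\int|\nabla u|\le e^{Kt}\Per(E),\qquad\int_E(1-u)\le e^{Kt}\sqrt{\frac t2}\,\Per(E).
$$
\end{lemma}

\begin{proof}
Let $0\le f\le1$ be Lipschitz. Under (\ref{curv}) and the convexity of $\partial M$, the Bakry-\'Emery estimate $|\nabla P_tf|\le e^{Kt}P_t|\nabla f|$ holds (cf. Chapter 3 of \cite{Wa}). It implies $\int|\nabla P_tf|\le e^{Kt}\int|\nabla f|$, and also
$$
\frac14\ge P_t(f^2)-(P_tf)^2=2\int_0^tP_s|\nabla P_{t-s}f|^2\,ds\ge2te^{-2Kt}|\nabla P_tf|^2.
$$
Consequently
$$
\int f(f-P_tf)=\int_0^t\!\!\int\langle\nabla f,\nabla P_sf\rangle\,ds\le e^{Kt}\sqrt{\frac t2}\int|\nabla f|.
$$
Now let $f\to1_E$ along a sequence which realizes the perimeter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $K=0$]
Let $h'>h$, and choose $E$ with $0<v=m(E)\le\frac12$ and $\Per(E)\le h'v$. Put
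$$
t=\frac1{16h'^2},\qquad u=P_t1_E,\qquad a=\sqrt2\,h',\qquad p=h'v,\qquad c=34h'.
$$
Lemma \ref{heat} gives (\ref{ap}). Applied at time $2t$, it also gives $\int u^2=\int_EP_{2t}1_E\ge\frac34v$. Hence the variance of $u$ satisfies $\Var u\ge\frac34v-v^2\ge\frac v4$.

Integrating (\ref{eik}) shows that $\int|\nabla\theta|^2\le1$, so $\Var\theta\le1/\mu_1$. Therefore
$$
S\ge c\sqrt{\Var\left(u-\frac\theta\ell\right)}\ge c\left(\frac{\sqrt v}{2}-\frac1{\ell\sqrt{\mu_1}}\right).
$$
As $K=0$, condition (\ref{Kl}) puts no restriction on $\ell$. Fix $\ell$ so large that $S^2\ge\frac{33}{34}\cdot\frac{c^2v}{4}$. For $\omega^2\ge2ca$, Lemma \ref{mass} then yields $I\ge\frac{33}{8}p-o(1)$.

So Corollary \ref{criterion} applies. Since $ca<49h'^2$, it gives $\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le100h'$. Let $h'\to h$.
\end{proof}

When $K>0$ the length $\ell$ is restricted, and we have to exclude that $\theta/\ell$ simply follows $u$ while $\rho$ stays small. In that case $\theta$ would increase by about $\ell$ across a layer of much smaller width, which (\ref{eq2}) forbids.

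\begin{proof}[Proof of (\ref{mainK})]
Choose $E$ with $0<v=m(E)\le\frac12$ and $\Per(E)\le2hv$. Put
$$
r=\frac{1}{14000(h+\sqrt K)},\qquad u=P_{r^2}1_E,\qquad a=c=\frac1r,\qquad p=4hv,\qquad\ell=7000\,r.
$$
Then (\ref{Kl}) holds and $e^{Kr^2}\le2$. Lemma \ref{heat} gives (\ref{ap}). Since $\int u=v$, it also gives
$$
\|u-1_E\|^2\le\int|u-1_E|=2\int_E(1-u)\le2rp.
$$
By Corollary \ref{criterion} it suffices to show that $I\ge4p$ when $\omega^2\ge2/r^2$ and $\epsilon$ is small.

Assume on the contrary that $I<4p$, and let $g=\theta/\ell\in[0,1]$. For small $\epsilon$, Lemma \ref{mass} gives $\|u-g\|^2=S^2/c^2\le9rp$ and $\int\rho|\nabla\theta|^2\le7\ell p$. Hence $\|g-1_E\|^2\le20rp$, and the set $B=\{|g-1_E|\ge\frac13\}$ satisfies
\begin{equation}\label{Bset}
m(B)\le180\,rp=720\,rhv\le\frac v2.
\end{equation}
We estimate $\int_U|\nabla\theta|$ in two ways, where $U=\{\frac13<g<\frac23\}\subset B$.

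For $\frac13<\tau<\frac23$ the set $\{g>\tau\}$ coincides with $E$ outside $B$. By (\ref{Bset}), this set and its complement both have measure at least $v/2$. So its perimeter is at least $hv/2=p/8$, and the coarea formula gives
\begin{equation}\label{lower}
\int_U|\nabla\theta|\ge\frac{\ell p}{24}>290\,rp.
\end{equation}

On the other hand let $\chi=g(1-g)$. Then $\chi\le|g-1_E|$ and $|\nabla\chi|\le|\nabla\theta|/\ell$. Integrating by parts,
$$
\int\frac{\chi^2}{\rho}L(\rho^2)=\int\left(\frac{2\chi^2|\nabla\rho|^2}{\rho}-4\chi\langle\nabla\chi,\nabla\rho\rangle\right)\ge-2\int\rho|\nabla\chi|^2.
$$
Thus (\ref{eik}) implies
$$
\int\chi^2|\nabla\theta|^2\le\int\chi^2+\frac{2}{\omega^2\ell^2}\int\rho|\nabla\theta|^2\le20rp+\frac{7r^2p}{\ell}\le21rp.
$$
Since $\chi\ge\frac29$ on $U$, the Cauchy-Schwarz inequality and (\ref{Bset}) give
$$
\int_U|\nabla\theta|\le\frac92\sqrt{180\cdot21}\;rp<280\,rp.
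$$
This contradicts (\ref{lower}). Hence $\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le10\sqrt2/r$, which implies (\ref{mainK}).
\end{proof}

\begin{remark}
The term $\sqrt K$ cannot be dropped. On hyperbolic surfaces of genus two with a short separating geodesic, $h$ and $\mu_1$ are arbitrarily small, while $\mu_2\ge\frac14$ by \cite{OR}.
\end{remark}

\section{Higher gaps of Schr\"odinger operators with convex potential}

\begin{theorem}\label{dirichlet}
Let $\Omega\subset\mathbb R^n$ be a bounded convex domain and let $q$ be bounded and convex on $\Omega$. Then the Dirichlet eigenvalues of $\mathcal L_q$ satisfy (\ref{main1}) for every $k\ge0$.
\end{theorem}

\begin{proof}
Dirichlet eigenvalues converge under an exhaustion of $\Omega$ by smooth convex subdomains, and under uniform convergence of the potential. So we may assume that $\partial\Omega$ is smooth and $q\in C^\infty(\overline\Omega)$. Then $\phi_0\in C^\infty(\overline\Omega)$ is log-concave (\cite{BL}, see also Section 3 of \cite{Ni}). By Hopf's lemma, $\phi_0^2+|\nabla\phi_0|^2$ is bounded below by a positive constant.

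For small $\delta>0$ the set $\Omega_\delta=\{\phi_0>\delta\}$ is smooth and convex. Theorem \ref{main} applies to $\overline{\Omega_\delta}$ with $K=0$ and $dm$ proportional to $\phi_0^2\,dx$. Denote the corresponding eigenvalues by $\mu_k(\delta)$. It suffices to prove that $\mu_k(\delta)\to\lambda_k-\lambda_0$ as $\delta\to0$. Below, integrals are taken over $\Omega_\delta$ with respect to $dx$.

If $\varphi\in C_c^\infty(\Omega)$ and $\delta$ is small, then
$$
\int\phi_0^2\left|\nabla\frac{\varphi}{\phi_0}\right|^2=\int\left(|\nabla\varphi|^2+(q-\lambda_0)\varphi^2\right).
$$
The min-max principle gives $\limsup\mu_k(\delta)\le\lambda_k-\lambda_0$.

Conversely, let $f$ lie in the span of the first $k+1$ Neumann eigenfunctions on $\Omega_\delta$, with $\int f^2\phi_0^2=1$. Then $\int|\nabla f|^2\phi_0^2\le\mu_k(\delta)$, which is bounded. Since $\partial_\nu\phi_0<0$ on $\partial\Omega_\delta$, we have $\int\operatorname{div}(f^2\phi_0\nabla\phi_0)\le0$. This gives
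$$
\int f^2|\nabla\phi_0|^2\le\int(\lambda_0-q)f^2\phi_0^2+2\int|f\nabla\phi_0|\,|\phi_0\nabla f|.
$$
Hence $\int f^2|\nabla\phi_0|^2$, and therefore $\int f^2$, is bounded independently of $\delta$ and $f$. The function $\varphi=(\phi_0-\delta)f$, extended by zero, lies in $H_0^1(\Omega)$. It satisfies $\int\varphi^2=1-O(\delta)$ and
\begin{eqnarray*}
\int\left(|\nabla\varphi|^2+(q-\lambda_0)\varphi^2\right)&=&\int(\phi_0-\delta)^2|\nabla f|^2+\delta\int(\lambda_0-q)(\phi_0-\delta)f^2\\
&\le&\mu_k(\delta)+O(\delta).
\end{eqnarray*}
By the min-max principle again, $\lambda_k-\lambda_0\le\mu_k(\delta)+O(\delta)$.
\end{proof}

\begin{remark}
The Euclidean test functions $e^{i\omega x_j}\phi_0$ (cf. \cite{CZY}) give an estimate of the form (\ref{main1}) with a multiple of $\|\partial_j\phi_0\|/\|\phi_0\|$ on the right. By the argument of \cite{PPW}, $\sqrt{\lambda_1-\lambda_0}\le2\|\partial_j\phi_0\|/\|\phi_0\|$. Theorem \ref{dirichlet} shows that under convexity the fundamental gap itself suffices.
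\end{remark}

\section{Further applications of the gap estimate}
We first record the consequences for the ratios of eigenvalues.

\begin{corollary}\label{ratio}
Let $M$ and $V$ be as in Section 2 with $K=0$. Then for all $k\ge1$
$$
\mu_{k+1}-\mu_k\le40400\sqrt{\mu_1\mu_k},\qquad\mu_{k+1}\le201^2\mu_k,\qquad\mu_k\le(200k)^2\mu_1.
$$
The same holds for the Neumann eigenvalues of any bounded convex domain in $\mathbb R^n$, and for the numbers $\lambda_k-\lambda_0$ of Theorem \ref{dirichlet}.
\end{corollary}

\begin{proof}
The first two inequalities follow from (\ref{main0}) and $\mu_1\le\mu_k$, and the third by summing (\ref{main0}). Nonsmooth convex domains are handled by the continuity of Neumann eigenvalues under Hausdorff convergence of convex domains (cf. Chapter 2 of \cite{He}). For the last statement use (\ref{main1}).
\end{proof}

The second inequality answers the question recalled in the introduction. Secondly, in a fixed dimension the gaps can be bounded by the same data which bound the first eigenvalue.

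\begin{corollary}\label{diam}
Let $M^n$ be closed and connected, with diameter $D$ and $\Ric\ge-(n-1)\kappa$, where $\kappa\ge0$. Then the eigenvalues of the Laplacian satisfy
$$
\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\le C(n)\left(\sqrt\kappa+\frac1D\right)\qquad\mbox{for all }k\ge0.
$$
If $\kappa=0$, then $\mu_{k+1}/\mu_k\le1+C(n)k^{-1/n}$ for all $k\ge1$.
\end{corollary}

\begin{proof}
Cheng's estimate \cite{Cg} gives $\mu_1\le C(n)(\kappa+D^{-2})$. Combine this with $h\le2\sqrt{\mu_1}$ and (\ref{mainK}). For $\kappa=0$, divide by $\sqrt{\mu_k}$ and use the bound $\mu_k\ge c(n)k^{2/n}D^{-2}$ of Li and Yau \cite{LY}.
\end{proof}

Both estimates have the optimal order as $k\to\infty$. On the unit sphere the distinct eigenvalues are $j(j+n-1)$, and the jump from the $j$-th to the next occurs at an index $k$ comparable to $j^n$. There $\sqrt{\mu_{k+1}}-\sqrt{\mu_k}\to1$, and $\mu_{k+1}/\mu_k-1$ is comparable to $1/j$.

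The numerical constants above are certainly not optimal. We do not know whether $200$ can be replaced by $1$ in (\ref{main0}), that is, whether the first gap of $\sqrt{-L}$ is always the largest one.

\begin{thebibliography}{PPW}
\bibitem[AC]{AC} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. 24 (2011), 899--916.
\bibitem[BL]{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.
\bibitem[Bu]{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 213--230.
\bibitem[CL]{CL} N. Charalambous and Z. Lu, \emph{On the spectrum of the Laplacian}, Math. Ann. 359 (2014), 211--238.
\bibitem[Ch]{Ch} J. Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, Problems in Analysis, Princeton Univ. Press, 1970, 195--199.
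\bibitem[CZY]{CZY} D. Chen, T. Zheng and H. Yang, \emph{Estimates of the gaps between consecutive eigenvalues of Laplacian}, Pacific J. Math. 282 (2016), 293--311.
\bibitem[Cg]{Cg} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975), 289--297.
\bibitem[Ci]{Ci} G. Cimatti, \emph{Remark on existence and uniqueness for the thermistor problem under mixed boundary conditions}, Quart. Appl. Math. 47 (1989), 117--121.
\bibitem[DEP]{DEP} L. De Pascale, L. C. Evans and A. Pratelli, \emph{Integral estimates for transport densities}, Bull. London Math. Soc. 36 (2004), 383--395.
\bibitem[Ev]{Ev} L. C. Evans, \emph{Towards a quantum analog of weak KAM theory}, Comm. Math. Phys. 244 (2004), 311--334.
\bibitem[Fu1]{Fu1} K. Funano, \emph{Eigenvalues of Laplacian and multi-way isoperimetric constants on weighted Riemannian manifolds}, arXiv:1307.3919.
\bibitem[Fu2]{Fu2} K. Funano, \emph{Applications of the `ham sandwich theorem' to eigenvalues of the Laplacian}, Anal. Geom. Metr. Spaces 4 (2016), 317--325.
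\bibitem[FS]{FS} K. Funano and T. Shioya, \emph{Concentration, Ricci curvature, and eigenvalues of Laplacian}, Geom. Funct. Anal. 23 (2013), 888--936.
\bibitem[He]{He} A. Henrot, \emph{Extremum problems for eigenvalues of elliptic operators}, Birkh\"auser, 2006.
\bibitem[Ho]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968), 193--218.
\bibitem[Le]{Le} M. Ledoux, \emph{Spectral gap, logarithmic Sobolev constant, and geometric bounds}, Surveys in Differential Geometry IX, International Press, 2004, 219--240.
\bibitem[Li]{Li} P. Li, \emph{Eigenvalue estimates on homogeneous manifolds}, Comment. Math. Helv. 55 (1980), 347--363.
\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.
\bibitem[Lb]{Lb} G. M. Lieberman, \emph{Oblique derivative problems for elliptic equations}, World Scientific, 2013.
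\bibitem[Liu]{Liu} S. Liu, \emph{An optimal dimension-free upper bound for eigenvalue ratios}, arXiv:1405.2213.
\bibitem[Ni]{Ni} L. Ni, \emph{Estimates on the modulus of expansion for vector fields solving nonlinear equations}, J. Math. Pures Appl. 99 (2013), 1--16.
\bibitem[OR]{OR} J.-P. Otal and E. Rosas, \emph{Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$}, Duke Math. J. 150 (2009), 101--115.
\bibitem[PPW]{PPW} L. E. Payne, G. P\'olya and H. F. Weinberger, \emph{On the ratio of consecutive eigenvalues}, J. Math. and Phys. 35 (1956), 289--298.
\bibitem[Wa]{Wa} F.-Y. Wang, \emph{Analysis for diffusion processes on Riemannian manifolds}, World Scientific, 2014.
\end{thebibliography}

\end{document}
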